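\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm,booktabs,fullpage,times,enumitem}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\odd}{odd}
\DeclareMathOperator{\Var}{Var}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cube}[1]{\{\pm1\}^{#1}}
\newcommand{\x}{\bm{x}}
\newcommand{\z}{\bm{z}}
\newcommand{\vv}{\bm{v}}
\newcommand{\w}{\bm{w}}
\newcommand{\s}{\bm{s}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\PTF}{\mathcal{P}}

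\title{Testing Threshold Functions over the Hypercube\\ with an Optimal Number of Random Examples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that $O(\sqrt n/\eps^2)+\poly(1/\eps)\log n$ uniformly random labeled examples suffice to test, in polynomial time, whether a function on $\cube n$ is a halfspace or is $\eps$-far from all halfspaces. The first term is optimal. Testers using a sublinear number of examples were known for the Gaussian and other rotation-invariant distributions. Over the hypercube, the best previous bound was $O(n/\eps)$, the cost of learning.

We also determine the sample complexity for every constant degree. For small constant $\eps$, testing degree-$d$ polynomial threshold functions over the hypercube takes $\Theta(n^{d/2})$ examples, the square root of their VC dimension.

The halfspace tester builds on a recent idea from robust learning, which treats the influential variables of a halfspace as a generalized linear model (GLM). We show that the optimal loss of this small model predicts the degree-one Fourier weight on the remaining variables, and that a function meeting the prediction is close to a halfspace.
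\end{abstract}

\section{Introduction}

A learner who holds a small labeled dataset may want to know whether a class of models fits it before paying for enough data to train one. \emph{Sample-based property testing} formalizes this question \cite{GGR98,KR00,BBBY12}. The tester sees independent examples $(\x,f(\x))$ and cannot choose the points. It must accept if $f$ is in the class and reject if $f$ is $\eps$-far from it. Learning gives a tester, so the goal is to use far fewer examples than learning does.

For halfspaces under \emph{continuous} distributions this goal has been reached. Under the Gaussian distribution $\tilde\Theta(\sqrt n)$ examples are necessary and sufficient \cite{BBBY12}, and the upper bound extends to all rotation-invariant distributions \cite{Har19}. These testers rely on a geometric fact: halfspaces are the sets of a given measure whose center of mass lies farthest from the origin.

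This characterization fails on the hypercube. A dictator and a majority are both balanced halfspaces, yet their degree-one Fourier weights are $1$ and about $2/\pi$. Halfspaces over the hypercube can be tested with $\poly(1/\eps)$ \emph{membership queries} \cite{MORS10}, but that tester works inside subcubes obtained by fixing $\poly(1/\eps)$ coordinates. A random example lands in such a subcube with probability $2^{-\poly(1/\eps)}$. Recent accounts of halfspace testing \cite{CFHPS26,CFHS26b} list no sample-based tester for the hypercube that improves on learning, and we know of none for polynomial threshold functions (PTFs) of higher degree.

\begin{center}
\fbox{\parbox{0.78\linewidth}{\centering\textbf{How many random examples are needed to test threshold functions over the hypercube?}}}
\end{center}

We answer this question for halfspaces and for PTFs of every constant degree. Let $\PTF_d$ be the class of functions $\sign(p(\x))$ with $\deg p\le d$, and let $\dist(f,\PTF_d)=\min_{h\in\PTF_d}\Pr[f(\x)\ne h(\x)]$. All examples are uniform on $\cube n$.

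\begin{theorem}[Halfspaces]\label{thm:half}
There are a constant $c>0$ and an algorithm with the following guarantee. Given $\eps\in(0,1/2)$ and random examples of $f:\cube n\to\cube{}$, with probability at least $0.9$ it accepts if $\dist(f,\PTF_1)\le c\eps^{60}$ and rejects if $\dist(f,\PTF_1)>\eps$. It uses
\[
O\bigl(\sqrt n/\eps^2+\eps^{-120}\log(n/\eps)\bigr)
\]
examples and runs in time $n^{3/2}\poly(1/\eps)$.
\end{theorem}

\begin{theorem}[Every degree]\label{thm:ptf}
For every $d\ge1$ and $\eps\in(0,1/2)$ there are a constant $C_{d,\eps}$ and a polynomial-time algorithm that uses $C_{d,\eps}\,n^{d/2}$ random examples of $f:\cube n\to\cube{}$ and, with probability at least $0.9$, accepts if $f\in\PTF_d$ and rejects if $\dist(f,\PTF_d)>\eps$.
\end{theorem}

\begin{theorem}[Lower bound]\label{thm:lower}
Fix $d\ge1$. If $n$ is large enough and $n^{-d/12}\le\eps\le1/60$, then every $\eps$-tester for $\PTF_d$ that succeeds with probability $2/3$ needs $\Omega_d(n^{d/2}/\eps^2)$ random examples.
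\end{theorem}

Thus the sample complexity of testing halfspaces is $\Theta(\sqrt n/\eps^2)$ whenever $n^{-1/240}\le\eps\le1/60$. For degree $d$ it is $\Theta(n^{d/2})$ for every fixed $\eps\le 1/60$. Table~\ref{tab:comparison} compares these bounds with earlier ones. We have not optimized the exponents $60$ and $120$. We do not obtain a reasonable dependence on $\eps$ for $d\ge2$: the constant $C_{d,\eps}$ inherits an Ackermann-type bound from \cite{DK19}, and making it polynomial in $1/\eps$ remains open.

\begin{table}[h]
\centering
\begin{tabular}{c c c c}
\toprule
\textbf{Class} & \textbf{Distribution} & \textbf{Examples} & \textbf{Reference}\\ \midrule
Halfspaces & Gaussian & $\tilde O(\sqrt n)\poly(1/\eps)$ & \cite{BBBY12}\\
Halfspaces & rotation-invariant & $\tilde O(\sqrt n)\poly(1/\eps)$ & \cite{Har19}\\
Halfspaces & hypercube & $O(n/\eps)$ & learning; see \cite{CFHPS26}\\
Halfspaces & hypercube & $\Theta(\sqrt n/\eps^2)$ for $\eps\ge n^{-1/240}$ & \textbf{This work}\\ \midrule
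Degree-$d$ PTFs & hypercube & $O(n^d/\eps)$ & learning\\
Degree-$d$ PTFs & hypercube & $\Theta(n^{d/2})$ for constant $\eps$ & \textbf{This work}\\
\bottomrule
\end{tabular}
\caption{Testing threshold functions from random examples.}
\label{tab:comparison}
\end{table}

\subsection*{Related Work}

\paragraph{Testing Halfspaces.}
Matulef, O'Donnell, Rubinfeld and Servedio \cite{MORS10} introduced the approach of comparing the degree-one Fourier weight of a function with the value that its mean predicts. Our test is a version of theirs in which the mean is replaced by a fitted GLM. That the degree-one weight can be estimated from about $\sqrt n$ examples is the basis of \cite{BBBY12,Har19}. Our lower bound, like that of \cite{BBBY12}, compares two Gaussian vectors.

Without assumptions on the distribution, testing halfspaces is as hard as learning them \cite{BFH21,CP22,CFHPS26}, and \cite{BFH21} gives lower bounds for PTFs as well. Intermediate models are studied in \cite{CFHS26a,CFHS26b}.

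\paragraph{Robust Learning over the Hypercube.}
Our starting point is the robust halfspace learner of Chandrasekaran, Klivans, Stavropoulos and Vasilyan \cite{CKSV25}. They order the variables by estimated influence and use the critical index \cite{Ser07,DGJSV10} to split them into a head and a regular tail. They then treat the tail as Gaussian noise, so that the head follows a GLM. They fit this GLM with the matching loss \cite{AHW95,Kan18}, from a sample whose size does not depend on the weights and is too small to contain a corrupted label. Sections~\ref{sec:head} and~\ref{sec:glm} adapt these ideas, with complete proofs. Their algorithm goes on to learn the tail, which costs at least $n$ examples. Our contribution for halfspaces is to certify the tail without learning it.

\paragraph{Chow Parameters.}
The Fourier coefficients of degree at most $d$, called the Chow parameters, determine a degree-$d$ PTF robustly. This was shown in \cite{OS11,DDFS14} for $d=1$ and by Diakonikolas and Kane \cite{DK19} for all $d$. Theorem~\ref{thm:ptf} uses the latter result. Already for $d=1$ the required accuracy is smaller than any power of $\eps$ \cite{DDFS14}, which is why Theorem~\ref{thm:half} takes a different route.

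\paragraph{Estimating Learnability.}
Kong and Valiant \cite{KV18} estimate the performance of the best linear model from a sublinear number of examples. They work in regression and in a Gaussian logistic model, and they combine polynomial approximation with unbiased estimators of moments. The proof of Theorem~\ref{thm:ptf} follows this general plan. It also uses random hashing of variables, a standard tool for juntas and PTFs \cite{FKRSS04,MZ13}.

\section{Brief Technical Overview}

\paragraph{Algorithm Outline.} The halfspace tester has three phases.
\begin{itemize}
\item \textbf{Phase 1: Locate the head.} Sort the variables by their estimated correlation with $f$. Each of the first $\poly(1/\eps)$ prefixes is a candidate head $H$, with tail $T=[n]\setminus H$.
\item \textbf{Phase 2: Fit the head.} For each candidate, find an affine function $a(\x_H)$ that minimizes the matching loss for the activation $\psi(a)=\E_{g\sim\mathcal N(0,1)}[\sign(a+g)]$.
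\item \textbf{Phase 3: Certify the tail.} Estimate $s^2=\sum_{i\in T}\widehat f(i)^2$ and compare it with the value predicted by $a$. Only this phase needs $\sqrt n$ examples.
\end{itemize}

\paragraph{Proof Outline.} Section~\ref{sec:overview-half} explains why the comparison in Phase 3 characterizes halfspaces. Section~\ref{sec:overview-ptf} describes the argument for higher degrees.

\subsection{The Matching Loss as a Test Statistic}\label{sec:overview-half}

Let $\vv$ be the unit vector in the direction of $(\widehat f(i))_{i\in T}$. The tester has too few examples to learn $\vv$, but it can check that $\vv$ has no large coordinate. In that case $\vv\cdot\x_T$ is nearly Gaussian, and $p(\x)=a(\x_H)+\vv\cdot\x_T$ satisfies
\[
2\E\bigl[|p|\,\ind_{f\ne\sign p}\bigr]=\E\bigl[|p|-fp\bigr]\approx\E\bigl[\,|a+g|-fa\,\bigr]-s .
\]
The first term on the right is the matching loss of $a$. So the loss of any head model is at least $s$, up to a small error, and near-equality forces $f$ to be close to the halfspace $\sign p$. Conversely, if $f$ is a halfspace with a regular tail, then its true head attains equality. Neither side of the comparison requires knowing $\vv$.

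Two refinements complete the proof. First, the head weights can be exponentially large, so we clip $a$ as in \cite{CKSV25}. Second, the direct conversion from loss to distance is wasteful when the tail rarely affects the label. We avoid the waste by counting only the errors on the side of the boundary where the Gaussian density decreases. One additional calibration check accounts for the other side. This gives the optimal factor $1/\eps^2$.

\subsection{Higher Degrees}\label{sec:overview-ptf}

For $d\ge2$ we again estimate the optimal value of a convex program without finding its solution. A function that is far from $\PTF_d$ shares its Chow parameters with a function that is noticeably non-Boolean. By \cite{DK19}, a PTF does not. This distinction survives hashing the variables into a constant number of buckets, so it suffices to estimate $\E[U(X)]$. Here $X$ is the hashed Chow vector and $U$ is a fixed continuous function.

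A polynomial in $X$ has an unbiased estimator, and $O(n^{d/2})$ examples suffice because the random signs force every index to appear at least twice. The obstacle is that the coordinates of $X$ are chaoses of degree $d$. For $d\ge3$ their tails can be too heavy for polynomials in $X$ to approximate $U$. We therefore reveal the buckets one at a time and add the conditional second moments of $X$ as new variables. Each has an exponential tail given the previous one, and so polynomials in the enlarged list do approximate $U$.

\section{Notation and Roadmap}

\paragraph{Notation.} Vectors in the cube and weight vectors are bold, $\x_H$ is the restriction of $\x$ to $H$, and $\x^S=\prod_{i\in S}x_i$. We write $\widehat f(S)=\E[f(\x)\x^S]$, $\dist(f,h)=\Pr[f\ne h]$ and $\sign(0)=1$. A vector $\vv$ is \emph{$\tau$-regular} if $\|\vv\|_2=1$ and $\|\vv\|_\infty\le\tau$. Let $g$ be a standard Gaussian, with density $\varphi$ and distribution function $\Phi$, and put
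\[
\psi(a)=2\Phi(a)-1,\qquad \Psi(a)=\E|a+g|,\qquad \ell(t)=\Psi(t)-t .
\]
For a label $y\in\cube{}$ we have $\ell(ya)=\Psi(a)-ya$. Up to an additive constant this is the matching loss $\int_0^a(\psi(z)-y)\,dz$.

In Sections~\ref{sec:head}--\ref{sec:together}, $C$ is a sufficiently large absolute constant, $O(\cdot)$ hides constants independent of $C$ unless we are counting examples or time, and
\begin{equation}\label{eq:params}
\gamma=\frac1{\lceil C/\eps^2\rceil},\qquad \delta=\gamma^3,\qquad k=\delta^{-3},\qquad \rho=\bigl\lceil\sqrt{2\ln(1/\delta)}\bigr\rceil .
\end{equation}
Let $\clip(t)=\max(-\rho,\min(\rho,t))$. We assume $n\ge2k$. Otherwise we append independent random bits to each example. This does not change $\dist(f,\PTF_1)$, because the extra bits of any halfspace can be fixed to their best values.

For a head $H$ with tail $T=[n]\setminus H$, and a function $A:\cube H\to[-\rho,\rho]$, define
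\begin{equation}\label{eq:stats}
\begin{aligned}
s&=\Bigl(\sum_{i\in T}\widehat f(i)^2\Bigr)^{1/2}, & b&=\E[2\varphi(A)],\\
R_1&=\E[(\psi(A)-f)A], & R_2&=\E[(\psi(A)-f)\sign(A)] .
\end{aligned}
\end{equation}
The number $b\in(0,1)$ is the value of $s$ that the model predicts. The residuals $R_1$ and $R_2$ measure its calibration.

\paragraph{Roadmap.} Algorithm~\ref{alg:main} is the halfspace tester. Sections~\ref{sec:head} and~\ref{sec:glm} show that a halfspace passes its checks for some head. Section~\ref{sec:tail} shows that a function passing them is close to a halfspace. Section~\ref{sec:together} proves Theorem~\ref{thm:half}. Sections~\ref{sec:ptf} and~\ref{sec:lower} prove Theorems~\ref{thm:ptf} and~\ref{thm:lower} and can be read independently. Standard facts are collected in Appendix~\ref{app:tools}.

\begin{algorithm}[htbp]
\caption{\textsc{TestHalfspace}$(\eps)$}\label{alg:main}
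\KwIn{$\eps\in(0,1/2)$ and random examples of $f$; parameters as in \eqref{eq:params}}
\KwOut{Accept or reject}
\BlankLine
\tcc{Locating the head (Section \ref{sec:head})}
From $C\delta^{-20}\log n$ examples, compute the empirical mean $c_i$ of $f(\x)x_i$ for each $i\in[n]$\;
Relabel the variables so that $|c_1|\ge|c_2|\ge\dots\ge|c_n|$\;
\BlankLine
\tcc{Measuring the degree-one weight}
Draw two sets of $C(\sqrt n/\eps^2+1/\eps^4)$ examples. Let $\widetilde W$ be the inner product of the two empirical means of $f(\x)\x$\;
Draw a set $S$ of $\delta^{-6}$ examples and a set $S'$ of $\delta^{-3}$ examples\;
\BlankLine
\For{$\Delta=0,1,\dots,k$}{
\tcc{Fitting the head (Section \ref{sec:glm})}
Let $H=[\Delta]$. Find an affine function $a$ for which $\E_{S}[\ell(f(\x)a(\x_H))]$ is within $5\delta$ of its infimum, and let $A=\clip(a)$\;
\tcc{Certifying the tail (Section \ref{sec:tail})}
Let $\widetilde b,\widetilde R_1,\widetilde R_2$ be the empirical versions of $b,R_1,R_2$ on $S'$, and let $\widetilde w=\widetilde W-\sum_{i\le\Delta}c_i^2$\;
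Accept if $|c_{\Delta+1}|\le5\delta$, $\max(\widetilde R_1,\widetilde R_2)\le\gamma$, and $\widetilde w\ge\widetilde b^2-\eps^2/100$\;
}
Reject\;
\end{algorithm}

\section{Locating the Head Variables}\label{sec:head}

\begin{definition}
A halfspace is \emph{$H$-structured} if it equals $\sign(a^*(\x_H)+\vv^*\cdot\x_T)$, where $a^*$ is affine and $\vv^*$ is $\delta$-regular.
\end{definition}

\begin{theorem}\label{thm:head}
Suppose that $\dist(f,\PTF_1)\le\delta^{10}$, that $|c_i-\widehat f(i)|\le\delta^{10}$ for all $i$, and that $|c_1|\ge\dots\ge|c_n|$. Then for some $\Delta\in\{0,\dots,k\}$ there is a $[\Delta]$-structured halfspace $h^*$ with $\dist(f,h^*)\le6\delta^7$.
\end{theorem}

We need two lemmas. The first is the weight-swapping argument of \cite{CKSV25}. The second is a form of the critical index lemma \cite{Ser07,DGJSV10}. Call a halfspace $\sign(\w\cdot\x+\theta)$ \emph{sorted} if $|w_1|\ge\dots\ge|w_k|\ge\max_{i>k}|w_i|$.

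\begin{lemma}\label{lem:swap}
Let $h$ be a halfspace with $|c_i-\widehat h(i)|\le\zeta$ for all $i$, where $|c_1|\ge\dots\ge|c_n|$. Then $h$ is within distance $k\zeta$ of a sorted halfspace.
\end{lemma}

\begin{proof}
After negating variables we may assume that all weights are nonnegative, so that $\widehat h(i)\ge0$. Suppose $w_i\ge w_j$, and let $h'$ be obtained by exchanging these two weights. Then $(h-h')(x_i-x_j)=4\cdot\ind_{h\ne h'}$ pointwise. The exchange also swaps the two Fourier coefficients, so taking expectations gives
\begin{equation}\label{eq:swap}
\dist(h,h')=\tfrac12\bigl(\widehat h(i)-\widehat h(j)\bigr).
\end{equation}
In particular, a larger weight has an at least as large coefficient.

Let $I_1\ge\dots\ge I_n$ be the numbers $\widehat h(i)$ in sorted order. Sorting does not increase $\ell_\infty$ distances, so $\bigl||c_j|-I_j\bigr|\le\zeta$. Hence the coefficient in position $j$ is at least $I_j-2\zeta$, for every $j$. We keep this invariant through $k$ steps of selection sort.

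At step $t$, the positions before $t$ hold the $t-1$ largest weights. Choose $j\ge t$ with the largest remaining weight, so that position $j$ has coefficient $I_t$, and exchange the weights in positions $t$ and $j$. By the invariant and \eqref{eq:swap}, this changes the function on at most a $\zeta$ fraction of inputs. Position $t$ now has coefficient $I_t$, and position $j$ has coefficient at least $I_t-2\zeta\ge I_j-2\zeta$. So the invariant is preserved.
\end{proof}

\begin{lemma}\label{lem:critical}
Every sorted halfspace is within distance $2\delta^7$ of a $[\Delta]$-structured halfspace for some $\Delta\le k$.
\end{lemma}

\begin{proof}
Let $\sigma_j^2=\sum_{i>j}w_i^2$. If some $\Delta<k$ has $\sigma_\Delta>0$ and $|w_{\Delta+1}|\le\delta\sigma_\Delta$, divide by $\sigma_\Delta$ and we are done. Otherwise we show that the halfspace is $2\delta^7$-close to $\sign(L)$, where $L=\theta+\sum_{i\le k}w_ix_i$. This is trivial if $\sigma_k=0$. So assume that $|w_j|>\delta\sigma_{j-1}$, and hence $\sigma_j^2\le(1-\delta^2)\sigma_{j-1}^2$, for all $j\le k$.

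Let $J=\lceil2\delta^{-2}\ln(3/\delta)\rceil$ and $r=\lceil7\log_2(1/\delta)\rceil$, and note that $2rJ\le k$. Up to index $k$, every $J$ steps shrink $\sigma_j$ by a factor of $\delta/3$ or less. Therefore $|w_{j+J}|\le\sigma_{j+J-1}\le(\delta/3)\sigma_{j-1}\le|w_j|/3$ whenever $j+J\le k$. Let $j^*=1+(r-1)J$ and $u=|w_{j^*}|$. The $2^r$ signed sums of $w_1,w_{1+J},\dots,w_{j^*}$ are then pairwise at least $u$ apart, so $\Pr[|L|<u/2]\le2^{-r}$. Also $\sigma_k\le(\delta/3)^r\sigma_{j^*-1}\le3^{-r}u$. By Chebyshev's inequality,
\[
\Pr\Bigl[\Bigl|\sum_{i>k}w_ix_i\Bigr|\ge u/2\Bigr]\le4\cdot9^{-r}\le2^{-r}.
\]
The distance to $\sign(L)$ is thus at most $2\cdot2^{-r}\le2\delta^7$.

Finally, $\sign(L)$ is $[k]$-structured. Increase $\theta$ slightly so that $L$ has no zeros, and rescale it to a function $a^*$ with $|a^*|>\sqrt n$ everywhere. Take $\vv^*=(1,\dots,1)/\sqrt{n-k}$, which is $\delta$-regular since $n\ge2k$.
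\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:head}]
Let $h$ be a halfspace closest to $f$. Then $|c_i-\widehat h(i)|\le3\delta^{10}$ for all $i$. The two lemmas give $h^*$ with $\dist(f,h^*)\le\delta^{10}+3k\delta^{10}+2\delta^7\le6\delta^7$.
\end{proof}

\section{Fitting the Head: The GLM Component}\label{sec:glm}

We now show that the fitted model passes every check when the head is correct. No bound on the weights is assumed.

\begin{theorem}\label{thm:glm}
Let $|H|\le k$, and suppose $\dist(f,h^*)\le6\delta^7$ for an $H$-structured halfspace $h^*$. Then $|\widehat f(i)|\le4\delta+12\delta^7$ for all $i\in T$. Moreover, the following holds with probability at least $0.98$ over a set $S$ of $\delta^{-6}$ examples. If $a$ is affine and $\E_S[\ell(fa)]$ is within $5\delta$ of its infimum, then $A=\clip(a)$ satisfies
\[
R_1\le\gamma/2,\qquad R_2\le\gamma/2,\qquad s\ge b-\gamma .
\]
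\end{theorem}

\begin{proof}
Write $h^*=\sign(a^*+\vv^*\cdot\x_T)$, $\mu=\E[h^*\mid\x_H]$ and $b^*=\E[2\varphi(a^*)]$. Flipping a tail variable can change $h^*$ only if $|a^*+\vv^*\cdot\x_T|\le2\delta$. By Fact~\ref{fact:be} this has probability at most $4\delta\varphi(0)+2\delta\le4\delta$, which proves the first statement.

Fact~\ref{fact:be} also gives $|\mu-\psi(a^*)|\le2\delta$. Both $\mu$ and $\psi(a^*)$ lie in $[-1,1]$ within $2e^{-(a^*)^2/2}$ of $\sign(a^*)$. Use the first bound when $|a^*|\le\rho$ and the second when $|a^*|>\rho$. This yields $|a^*|\,|\mu-\psi(a^*)|\le2\rho\delta$. Since $\Psi(a)=a\psi(a)+2\varphi(a)$, we get
\begin{equation}\label{eq:trueloss}
\bigl|\E[\ell(h^*a^*)]-b^*\bigr|=\bigl|\E[\Psi(a^*)-\mu a^*]-b^*\bigr|\le2\rho\delta .
\end{equation}

\begin{claim}\label{claim:loss}
With probability at least $0.98$, every $a$ as in the theorem has $\E[\ell(fA)]\le b^*+O(\rho\delta)$.
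\end{claim}

\begin{proof}
With probability at least $1-6\delta$, all labels in $S$ agree with $h^*$. We always have $h^*a^*\ge-|\vv^*\cdot\x_T|$, so Fact~\ref{fact:gauss} gives $0\le\ell(h^*a^*)\le2|\vv^*\cdot\x_T|+1$. This variable has second moment at most $9$. With probability at least $1-9\delta^4$, its mean on $S$ is within $\delta$ of its expectation. On these two events, \eqref{eq:trueloss} shows that $\E_S[\ell(fa)]\le b^*+O(\rho\delta)$.

The function $\ell$ is nonnegative and decreasing, and $\ell(\rho)\le\delta$. Hence $\ell(fA)\le\ell(fa)+\delta$ pointwise. Next, $\ell(fA)$ takes values in $[0,2\rho+1]$, and each of its superlevel sets is a halfspace in the vector $f(\x)(1,\x_H)\in\R^{|H|+1}$. By Fact~\ref{fact:vc}, with probability at least $0.99$ all such sets have empirical measure within $\delta$ of their true measure. Integrating over the level gives $\E[\ell(fA)]\le\E_S[\ell(fA)]+(2\rho+1)\delta$ for all affine $a$ simultaneously.
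\end{proof}

Condition on the event of Claim~\ref{claim:loss}. For every function $B$ of $\x_H$,
\begin{equation}\label{eq:calibrated}
\bigl|\E[(f-\psi(a^*))B]\bigr|\le(2\delta+12\delta^7)\|B\|_\infty\le3\delta\|B\|_\infty .
\end{equation}
Apply this with $B=A$, and then apply Fact~\ref{fact:gauss}(c):
\[
\E[\ell(fA)]\ge\E[\Psi(A)-\psi(a^*)A]-3\rho\delta\ge b^*+\tfrac12\E\bigl[(\psi(A)-\psi(a^*))^2\bigr]-3\rho\delta .
\]
Comparing with Claim~\ref{claim:loss}, we obtain
\begin{equation}\label{eq:recovery}
\E|\psi(A)-\psi(a^*)|=O(\sqrt{\rho\delta}).
\end{equation}
By \eqref{eq:calibrated} and \eqref{eq:recovery}, both $|R_1|$ and $|R_2|$ are $O(\rho^{3/2}\delta^{1/2})$.

We next compare $b$ with $b^*$. Since $(2\varphi)'(t)=-t\psi'(t)$, we have $|2\varphi(t)-2\varphi(t')|\le\rho|\psi(t)-\psi(t')|$ on $[-\rho,\rho]$. Replacing $a^*$ by $\clip(a^*)$ changes $2\varphi(a^*)$ by at most $\delta$ and does not increase $|\psi(A)-\psi(a^*)|$. So \eqref{eq:recovery} gives $|b-b^*|=O(\rho^{3/2}\delta^{1/2})$.

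Finally, we use Cauchy--Schwarz twice, then Fact~\ref{fact:be}, and then \eqref{eq:trueloss}:
\begin{align*}
s\ge\E[f\,\vv^*\cdot\x_T]&\ge\E[h^*\,\vv^*\cdot\x_T]-2\sqrt{6\delta^7}\\
&=\E\bigl[|a^*+\vv^*\cdot\x_T|-h^*a^*\bigr]-2\sqrt{6\delta^7}\\
&\ge\E[\Psi(a^*)-\mu a^*]-2\delta\ \ge\ b^*-O(\rho\delta).
\end{align*}
All error terms are $O(\rho^{3/2}\gamma^{3/2})$, which is at most $\gamma/2$ when $C$ is large.
\end{proof}

\section{Certifying the Tail}\label{sec:tail}

In this section $f$ is an arbitrary Boolean function.

\begin{theorem}\label{thm:tail}
Let $a$ be an affine function of $\x_H$ and let $A=\clip(a)$. Suppose that
\[
\max_{i\in T}|\widehat f(i)|\le6\delta,\qquad \max(R_1,R_2)\le2\gamma,\qquad s^2\ge b^2-\eps^2/64 .
\]
Then $\dist(f,\PTF_1)\le\eps$.
\end{theorem}

The main step is a stability inequality. The factor $b$ under the square root is what allows us to estimate $s^2$ only to accuracy of order $\eps^2$, even when $s$ is small.

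\begin{lemma}\label{lem:stability}
Let $\vv\in\R^T$ be $\tau$-regular, let $p=A(\x_H)+\vv\cdot\x_T$, and let $\Gamma=b+R_1+\tau-\sum_{i\in T}v_i\widehat f(i)$. Then $\Gamma\ge0$ and
\[
\dist(f,\sign p)\le R_2/2+2\sqrt{b\Gamma}+5\tau .
\]
\end{lemma}

\begin{proof}
By Fact~\ref{fact:be}, $\E|p|\le\E[\Psi(A)]+\tau$. Also $\E[\Psi(A)-fA]=b+R_1$. Therefore
\begin{equation}\label{eq:gap}
0\le2\E\bigl[|p|\,\ind_{f\ne\sign p}\bigr]=\E[|p|-fp]\le\Gamma .
\end{equation}
Split the event $f\ne\sign p$ into
\[
E_1=\{\sign p=\sign A,\ f\ne\sign A\}\quad\text{and}\quad E_2=\{\sign p\ne\sign A,\ f=\sign A\}.
\]
Since $\Phi(-|A|)=(1-\psi(A)\sign A)/2$, the definition of $R_2$ gives
\begin{equation}\label{eq:headerror}
\Pr[f\ne\sign A]=\E[\Phi(-|A|)]+R_2/2 .
\end{equation}
By Fact~\ref{fact:be}, $\Pr[\sign p\ne\sign A]\ge\E[\Phi(-|A|)]-\tau$. Hence
\[
\Pr[E_1]-\Pr[E_2]=\Pr[f\ne\sign A]-\Pr[\sign p\ne\sign A]\le R_2/2+\tau .
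\]

It remains to bound $\Pr[E_2]$. Fix $t>0$. If $\sign p\ne\sign A$ and $|p|\le t$, then $-\sign(A)\,\vv\cdot\x_T$ lies in $[|A|,|A|+t]$. The Gaussian density on this interval is at most $\varphi(A)$. So this event has probability at most $tb/2+2\tau$. By \eqref{eq:gap}, the part of $E_2$ with $|p|>t$ has probability at most $\Gamma/(2t)$. Optimizing over $t$ gives $\Pr[E_2]\le\sqrt{b\Gamma}+2\tau$. The lemma follows, because $\dist(f,\sign p)=2\Pr[E_2]+(\Pr[E_1]-\Pr[E_2])$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tail}]
Suppose first that $b\le\eps/2$. We have $\Phi(-|t|)\le\frac12e^{-t^2/2}\le2\varphi(t)$ for all $t$. So \eqref{eq:headerror} gives $\dist(f,\sign a)\le b+\gamma\le\eps$.

Now suppose $b>\eps/2$. Then $s\ge\eps/3$. The unit vector $\vv=(\widehat f(i))_{i\in T}/s$ has $\|\vv\|_\infty\le18\delta/\eps\le\gamma$, so Lemma~\ref{lem:stability} applies with $\tau=\gamma$ and $\Gamma\le b-s+3\gamma$. Since $b(b-s)\le\max(0,b^2-s^2)\le\eps^2/64$ and $b\le1$,
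\[
\dist(f,\sign p)\le6\gamma+2\sqrt{\eps^2/64+3\gamma}\le\eps/2 .
\]
The function $\sign p$ agrees with the halfspace $\sign(a+\vv\cdot\x_T)$ whenever $|\vv\cdot\x_T|<\rho$. This fails with probability at most $2\delta\le\eps/2$.
\end{proof}

\section{Putting Everything Together}\label{sec:together}

\begin{proof}[Proof of Theorem~\ref{thm:half}]
We run Algorithm~\ref{alg:main} and choose $c$ so that $c\eps^{60}\le\delta^{10}$.

\paragraph{Accuracy of the estimates.} Each of the following events has probability at least $0.99$.
\begin{enumerate}[label=(\roman*)]
\item $|c_i-\widehat f(i)|\le\delta^{10}$ for all $i$. This follows from Hoeffding's inequality and a union bound.
\item For every $\Delta$, the numbers $\widetilde b,\widetilde R_1,\widetilde R_2$ are within $\delta$ of $b,R_1,R_2$. The functions $A$ are independent of $S'$, and the averaged quantities are bounded by $2\rho$, so Hoeffding's inequality applies again.
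\item $|\widetilde W-\sum_i\widehat f(i)^2|\le\eps^2/400$. With $N$ examples per set, each empirical mean has covariance at most $I/N$, and its expectation has norm at most $1$. So $\widetilde W$ is unbiased, with variance at most $2/N+n/N^2\le3\eps^4/C$. Now use Chebyshev's inequality.
\end{enumerate}
Assume that all three hold. Then $|\widetilde w-s^2|\le\eps^2/400+2k\delta^{10}\le\eps^2/300$ and $|\widetilde b^2-b^2|\le2\delta$ in every iteration.

\paragraph{Completeness.} Let $\dist(f,\PTF_1)\le\delta^{10}$, and take $\Delta$ from Theorem~\ref{thm:head}. The set $S$ is independent of the ordering and of $\Delta$, so the conclusions of Theorem~\ref{thm:glm} hold for $H=[\Delta]$ except with probability $0.02$. They give $|c_{\Delta+1}|\le5\delta$ and $\widetilde R_1,\widetilde R_2\le\gamma$. They also give $s^2\ge b^2-2\gamma$, whence
\[
\widetilde w\ge\widetilde b^2-2\delta-2\gamma-\eps^2/300\ge\widetilde b^2-\eps^2/100 .
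\]
The algorithm therefore accepts with probability at least $0.95$.

\paragraph{Soundness.} Suppose the algorithm accepts in iteration $\Delta$. By the ordering, $|c_i|\le5\delta$ for all $i>\Delta$. So $|\widehat f(i)|\le6\delta$ on the tail. Also $R_1,R_2\le2\gamma$, and
\[
s^2\ge b^2-2\delta-\eps^2/100-\eps^2/300\ge b^2-\eps^2/64 .
\]
Theorem~\ref{thm:tail} gives $\dist(f,\PTF_1)\le\eps$.

\paragraph{Complexity.} Since $1/\delta=O(\eps^{-6})$, the number of examples is as stated, including the effect of padding. To fit the head, note that $\ell(t)\le\delta$ for $t\ge\rho$ and $\ell(t)+2t\le\delta$ for $t\le-\rho$. Take the maximum of $0$, $-2t$, and the tangents of $\ell$ on a grid of spacing $\delta$ in $[-\rho,\rho]$, rounded to rational lines with slopes in $[-2,0]$. With fine enough rounding, this maximum is within $2\delta$ of $\ell$ on all of $\R$. Minimizing its mean on $S$ is a linear program of size $\poly(1/\eps)$, and a solution is within $4\delta$ of the infimum for $\ell$. It suffices to evaluate $\psi$ and $\varphi$ to precision $\delta^2$. The remaining work is one sort and $O(n)$ arithmetic operations per example.
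\end{proof}

\section{Testing Polynomial Threshold Functions}\label{sec:ptf}

We now prove Theorem~\ref{thm:ptf}. Fix $d$ and $\eps$. In this section, a constant is a quantity that depends only on $d$ and $\eps$. For a real-valued function $G$ on a cube, let $\chi(G)=(\widehat G(S))_{|S|\le d}$ be its Chow vector. We use the following result.

\begin{theorem}[{\cite[Theorem 1 (Main Result)]{DK19}}]\label{thm:dk}
For every $d$ and $\theta>0$ there is $\kappa(\theta,d)>0$ such that the following holds in every dimension. If $h\in\PTF_d$, $G$ takes values in $[-1,1]$, and $\|\chi(h)-\chi(G)\|_2\le\kappa(\theta,d)$, then $\E|h-G|\le\theta$.
\end{theorem}

Set $\kappa=\kappa(\eps/16,d)$, $\lambda=4/\kappa^2$ and $m=\lceil24(d+1)^2\lambda/\eps\rceil$.

\subsection{A Statistic of the Hashed Chow Vector}

Choose $\pi:[n]\to[m]$ and $\s\in\cube n$ uniformly and independently. For a function $G$ on $\cube n$, define $G_{\pi,\s}$ on $\cube m$ by
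\[
G_{\pi,\s}(\z)=G(s_1z_{\pi(1)},\dots,s_nz_{\pi(n)}).
\]
For a vector $\chi=(\chi_S)_{|S|\le d}$ and a set $R\subseteq[m]$ with $|R|\le d$, let
\[
X_R(\chi;\pi,\s)=\sum_{S:\ \pi\text{ maps $S$ bijectively onto }R}\chi_S\,\s^S .
\]
The vector $X=(X_R)_R$ has constant dimension.

\begin{lemma}\label{lem:hash}
If $G:\cube n\to[-1,1]$, then $\E_{\pi,\s}\|\chi(G_{\pi,\s})-X(\chi(G);\pi,\s)\|_2^2\le3(d+1)^2/m$.
\end{lemma}

\begin{proof}
Let $\odd(S)$ be the set of buckets that receive an odd number of elements of $S$. Then $G_{\pi,\s}(\z)=\sum_S\widehat G(S)\s^S\z^{\odd(S)}$. Say that $S$ \emph{leaks} if $|\odd(S)|\le d$ and $\pi$ is not injective on $S$. The difference of the two vectors consists exactly of the terms from leaking sets. By orthogonality of the $\s^S$, the expectation equals $\sum_S\widehat G(S)^2\Pr[S\text{ leaks}]$.

If $|S|\le d$, this probability is at most $d^2/m$. Otherwise, single out $d+1$ elements of $S$, and condition on the buckets of the rest. Let $O$ be the odd set of the rest. If $|O|\ge2d+2$, then $S$ cannot leak. If $|O|\le2d+1$, then except with probability $(d+1)(3d+1)/m$ the $d+1$ elements fall in distinct buckets outside $O$, and again $S$ does not leak.
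\end{proof}

Define a continuous function $U$, with values in $[0,1]$, by
\[
U(\xi)=\min\Bigl\{1,\ \min_{G:\cube m\to[-1,1]}\bigl(\E[G^2]+\lambda\|\chi(G)-\xi\|_2^2\bigr)\Bigr\}.
\]

\begin{lemma}\label{lem:separation}
Let $X=X(\chi(f);\pi,\s)$. If $f\in\PTF_d$, then $\E[U(X)]\ge1-\eps/4$. If $\dist(f,\PTF_d)>\eps$, then $\E[U(X)]\le1-7\eps/8$.
\end{lemma}

\begin{proof}
Suppose $f\in\PTF_d$. Then $h=f_{\pi,\s}$ is also a degree-$d$ PTF. By Lemma~\ref{lem:hash} and Markov's inequality, $\|\chi(h)-X\|_2\le\kappa/2$ except with probability $\eps/8$. Assume that this holds, and consider any $G$. If $\|\chi(G)-X\|_2>\kappa/2$, its cost exceeds $1$. Otherwise Theorem~\ref{thm:dk} gives $\E|G-h|\le\eps/16$, and so $\E[G^2]\ge1-2\E|G-h|\ge1-\eps/8$. This proves the first statement.

Suppose $\dist(f,\PTF_d)>\eps$. By linear programming duality,
\[
\max\bigl\{\E[\nu]:\ \nu:\cube n\to[0,1],\ \chi(\nu f)=0\bigr\}=\min_{\deg p\le d}\E[\max(0,1-fp)]>\eps .
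\]
Take a maximizer $\nu$ and let $G=(1-\nu)f$. Then $\chi(G)=\chi(f)$ and $\E[G^2]\le1-\E[\nu]\le1-\eps$. Use $G_{\pi,\s}$ in the definition of $U(X)$. Each point at which $G_{\pi,\s}$ evaluates $G$ is uniformly distributed, so Lemma~\ref{lem:hash} gives $\E[U(X)]\le1-\eps+\eps/8$.
\end{proof}

\subsection{Approximating the Statistic by a Polynomial}

Let $\mathcal F_j$ be the information in $\pi$ and in the signs of buckets $1,\dots,j$. Define
\[
Y_j=\E\bigl[\|X\|_2^2\mid\mathcal F_j\bigr]\quad(0\le j\le m),\qquad Y=(Y_1,\dots,Y_m).
\]
If $\|\chi\|_2\le1$, then $Y_0\le1$ and $\E[Y_j]\le1$. Also $Y_m=\|X\|_2^2$.

\begin{lemma}\label{lem:approx}
There is a polynomial $Q$, depending only on $d$ and $\eps$, such that $\E|U(X)-Q(Y,X)|\le\eps/8$ for every $n$ and every $\chi$ with $\|\chi\|_2\le1$.
\end{lemma}

\begin{proof}
Each monomial of $X_R$ contains at most one sign from each bucket. So, given $\mathcal F_{j-1}$, the variable $Y_j$ is a sum of squares of affine functions of the signs in bucket $j$, and its mean is $Y_{j-1}$. By Fact~\ref{fact:hyper} and Minkowski's inequality, for all integers $r\ge1$,
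\begin{equation}\label{eq:moments}
\E[Y_j^r\mid\mathcal F_{j-1}]\le(2rY_{j-1})^r .
\end{equation}
This has two consequences. First, $\E[Y_j^r]\le(2r)^{jr}$. So every fixed polynomial in $(Y,X)$ has all its moments bounded uniformly in $n$ and $\chi$. Second, using $r!\ge(r/e)^r$,
\begin{equation}\label{eq:exp}
\E\bigl[e^{Y_j/(4eB)}\mid\mathcal F_{j-1}\bigr]\le\sum_{r\ge0}2^{-r}=2\qquad\text{whenever }Y_{j-1}\le B .
\end{equation}

Call a function $Z(Y,X)$ \emph{approximable} if, for all $q\ge1$ and $\theta>0$, some polynomial is within $\theta$ of it in $L^q$, uniformly in $n$ and $\chi$. By H\"older's inequality and the moment bounds, an approximable function times a polynomial is approximable.

Let $B=64m/\eps$. Let $\omega:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,B/2]$ and equal to $0$ beyond $B$. We claim that $Z_j=\prod_{i=1}^j\omega(Y_i)$ is approximable for all $j$. This is clear for $Z_0=1$. Assume it for $Z_{j-1}$, and fix $q$ and $\theta$. By Fact~\ref{fact:weier} there is a polynomial $P$ with
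\[
|\omega(y)-P(y)|\le\theta\,e^{y/(4eBq)}\qquad\text{for all }y\ge0 .
\]
The variable $Z_{j-1}\in[0,1]$ is determined by $\mathcal F_{j-1}$ and vanishes unless $Y_{j-1}\le B$. Hence \eqref{eq:exp} gives $\E|Z_j-Z_{j-1}P(Y_j)|^q\le2\theta^q$. Since $Z_{j-1}P(Y_j)$ is approximable and $\theta$ is arbitrary, the claim follows.

By Markov's inequality, $\E[1-Z_m]\le2m/B=\eps/32$. Where $Z_m\ne0$ we have $\|X\|_2^2\le B$. On this compact ball, the Weierstrass theorem gives a polynomial $P'$ within $\eps/32$ of $U$. Thus $\E|U(X)-Z_mP'(X)|\le\eps/16$. Take $Q$ within $\eps/16$ of the approximable function $Z_mP'(X)$ in $L^1$.
\end{proof}

\subsection{Estimating the Polynomial from Examples}

Let $F(\chi)=\E_{\pi,\s}[Q(Y,X)]$. We first describe $F$ as a polynomial in $\chi$.

\begin{definition}
A \emph{paired form} of order $t$ is a multilinear form
\[
\Lambda(\chi^1,\dots,\chi^t)=\sum_{|S_1|,\dots,|S_t|\le d}\alpha(S_1,\dots,S_t)\prod_{a=1}^t\chi^a_{S_a},
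\]
where $|\alpha|\le1$, and $\alpha(S_1,\dots,S_t)=0$ whenever some $i\in[n]$ lies in exactly one of the sets $S_a$.
\end{definition}

\begin{lemma}\label{lem:paired}
$F(\chi)$ is a linear combination of terms $\Lambda(\chi,\dots,\chi)$, where each $\Lambda$ is a paired form. The number of terms, their orders and their multipliers are constants. Each coefficient $\alpha(S_1,\dots,S_t)$ depends only on the intersection pattern of the sets.
\end{lemma}

\begin{proof}
We have $Y_j=\sum_R\E_{\s'}[X_R(\chi;\pi,\s')^2]$, where $\s'$ agrees with $\s$ on the first $j$ buckets and is freshly random elsewhere. Substitute this into a monomial of $Q$, with independent fresh signs for each factor $Y_j$. The expectation of the monomial becomes a sum of constantly many terms of the form $\E[\prod_{a=1}^tX_{R_a}(\chi;\pi,\s^a)]$. Define
\[
\Lambda(\chi^1,\dots,\chi^t)=\E\Bigl[\prod_{a=1}^tX_{R_a}(\chi^a;\pi,\s^a)\Bigr].
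\]
Its coefficient $\alpha(S_1,\dots,S_t)$ is the expectation of $\prod_a(\s^a)^{S_a}$ times an indicator that depends only on $\pi$. Given $\pi$, the tuples $(s^1_i,\dots,s^t_i)$ are independent across $i$, and each entry is a uniform sign. So the coefficient vanishes if some index appears exactly once. The last statement holds because the construction is symmetric in the indices.
\end{proof}

\begin{lemma}\label{lem:variance}
Let $\Lambda$ be a paired form of order $t$, and let $\chi=\chi(f)$. Let $\widetilde\chi^1,\dots,\widetilde\chi^t$ be the empirical Chow vectors of $t$ independent sets of $N\ge n^{d/2}$ examples. Then $\Lambda(\widetilde\chi^1,\dots,\widetilde\chi^t)$ has mean $\Lambda(\chi,\dots,\chi)$ and variance $O_{t,d}(n^{d/2}/N)$.
\end{lemma}

\begin{proof}
Write $\widetilde\chi^a=\chi+\xi^a$. The $\xi^a$ are independent and have mean zero. Since $f^2=1$ and the characters are orthonormal, their covariance is $(I-\chi\chi^\top)/N\preceq I/N$. Expand $\Lambda$ according to the set $\mathcal A\subseteq[t]$ of arguments that receive $\xi^a$. The terms are uncorrelated, and the term for $\mathcal A=\emptyset$ is the mean. Hence
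\[
\Var\le\sum_{\mathcal A\ne\emptyset}N^{-|\mathcal A|}\|\Lambda_{\mathcal A}\|_2^2,\qquad
\Lambda_{\mathcal A}\bigl((S_a)_{a\in\mathcal A}\bigr)=\sum_{(S_a)_{a\notin\mathcal A}}\alpha(S_1,\dots,S_t)\prod_{a\notin\mathcal A}\chi_{S_a}.
\]
It suffices to show that $\|\Lambda_{\mathcal A}\|_2^2=O_{t,d}(n^{d|\mathcal A|/2})$.

List each $S_a$ in increasing order. The \emph{pattern} of $(S_1,\dots,S_t)$ records the lengths of the lists and the partition of their positions into classes that hold the same index. There are $O_{t,d}(1)$ patterns, so by the triangle inequality we may treat one at a time. A class meets each list at most once. We may assume that it meets at least two lists, since otherwise $\alpha=0$. Divide the classes into three groups:
\begin{itemize}
\item $\mathcal C_0$, the classes that meet only lists in $\mathcal A$;
\item $\mathcal C_1$, the classes that meet lists both inside and outside $\mathcal A$;
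\item $\mathcal C_2$, the classes that meet only lists outside $\mathcal A$.
\end{itemize}
Each class in $\mathcal C_0$ uses at least two of the at most $d|\mathcal A|$ positions in $\mathcal A$. So $|\mathcal C_0|\le d|\mathcal A|/2$.

For $a\notin\mathcal A$, let $\theta_a$ be the array, indexed by the classes meeting list $a$, that equals $|\chi_S|$ when the indices list a set $S$ in increasing order and equals $0$ otherwise. Then $\|\theta_a\|_2\le1$. The part of $\Lambda_{\mathcal A}$ with this pattern has squared norm at most
\[
n^{|\mathcal C_0|}\sum_{\bm i\in[n]^{\mathcal C_1}}\ \sum_{\bm j,\bm j'\in[n]^{\mathcal C_2}}\ \prod_{a\notin\mathcal A}\theta_a(\bm i,\bm j)\,\theta_a(\bm i,\bm j').
\]
Every summation index here occurs in at least two factors. By Fact~\ref{fact:cs}, the double sum is at most $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ptf}]
The tester has $Q$ built in. It evaluates each paired form of Lemma~\ref{lem:paired} on independent empirical Chow vectors, each computed from $N=C'n^{d/2}$ examples. It combines the results into an estimate $\widetilde F$ of $F(\chi(f))$, and accepts if $\widetilde F\ge1-\eps/2$. There are constantly many forms of constant order, so this takes polynomial time and $O_{d,\eps}(N)$ examples.

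If the constant $C'$ is large enough, Lemma~\ref{lem:variance} and Chebyshev's inequality give $|\widetilde F-F(\chi(f))|\le\eps/8$ with probability at least $0.9$. By Lemma~\ref{lem:approx}, $\widetilde F$ is then within $\eps/4$ of $\E[U(X)]$. By Lemma~\ref{lem:separation}, $\widetilde F\ge1-\eps/2$ if $f\in\PTF_d$, and $\widetilde F\le1-5\eps/8$ if $\dist(f,\PTF_d)>\eps$.
\end{proof}

\section{A Matching Lower Bound}\label{sec:lower}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $D=\binom nd$ and $\beta=60\eps\le1$. Let $\phi(\x)=D^{-1/2}(\x^S)_{|S|=d}$. This is a unit vector with $\E[\phi\phi^\top]=I/D$. Draw $\w\sim\mathcal N(0,I_D)$ and an independent standard Gaussian $g_{\x}$ for each point of the cube. Define
\[
f_{\rm yes}(\x)=\sign(\w\cdot\phi(\x)),\qquad f_{\rm no}(\x)=\sign(\w\cdot\phi(\x)+\beta g_{\x}).
\]
Clearly $f_{\rm yes}\in\PTF_d$.

\paragraph{The function $f_{\rm no}$ is far from $\PTF_d$.}
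Let $M$ be the fraction of points with $|\w\cdot\phi(\x)|\le\beta$. Its mean is $u=\Pr[|g|\le\beta]\ge0.48\beta$. Suppose $g,g'$ are standard Gaussians with correlation $r$. The Hermite expansion shows that $\mathrm{Cov}(G(g),G(g'))\le|r|\Var G(g)$ for every square-integrable $G$. Hence
\[
\Var M\le u\E_{\x,\x'}|\phi(\x)\cdot\phi(\x')|\le u/\sqrt D=o(u^2),
\]
and $M\ge0.24\beta$ with probability $1-o(1)$.

Fix such a $\w$ and any $h\in\PTF_d$. Each of these points is a disagreement between $f_{\rm no}$ and $h$ with probability at least $\Phi(-1)>0.15$, independently. By the Chernoff bound, $\dist(f_{\rm no},h)\ge0.018\beta>\eps$ except with probability $\exp(-\Omega(\beta2^n))$. By Sauer's lemma, $|\PTF_d|\le2^{n^{O(d)}}$. So $f_{\rm no}$ is $\eps$-far from $\PTF_d$ with probability $1-o(1)$.

\paragraph{The two cases are hard to distinguish.}
Draw $N\le c'\sqrt D/\beta^2$ points, where $c'>0$ is small in terms of $d$. The assumption on $\eps$ gives $N=O_d(c'D^{2/3})$. In particular, the points are distinct with probability $1-o(1)$. Let $K$ be the Gram matrix of their feature vectors. Given distinct points, the labels are the signs of a sample from $\mathcal N(0,K)$ in the first case. In the second case they are the signs of a sample from $\mathcal N(0,K')$, where $K'=(K+\beta^2I)/(1+\beta^2)$.

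The matrix $K-I$ has zero diagonal, and $\E\|K-I\|_F^2\le N^2/D$. Expand $\mathrm{tr}(K-I)^4$ over closed walks of length four. A walk on four distinct points has expectation $D^{-3}$. A walk on three points has expectation $D^{-2}$. A walk on two points has expectation at most $9^dD^{-2}$, by Fact~\ref{fact:hyper}. Therefore
\[
\E\,\mathrm{tr}(K-I)^4\le N^4/D^3+2N^3/D^2+9^dN^2/D^2 .
\]
For small $c'$ and large $n$, this gives $\|K-I\|_{\rm op}\le1/2$ with probability at least $0.99$.

Assume this bound. Let $\lambda_i$ and $\lambda_i'$ be corresponding eigenvalues of the commuting matrices $K$ and $K'$, and let $r_i=\lambda_i/\lambda_i'$. Then $r_i\ge1/2$ and $|r_i-1|\le2\beta^2|\lambda_i-1|$. So
\[
\mathrm{KL}\bigl(\mathcal N(0,K)\,\|\,\mathcal N(0,K')\bigr)=\frac12\sum_i(r_i-1-\ln r_i)\le\frac12\sum_i(r_i-1)^2\le2\beta^4\|K-I\|_F^2 .
\]
By Pinsker's inequality, the two labeled samples are at total variation distance at most
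\[
\beta^2\E\|K-I\|_F+0.01+o(1)\le c'+0.01+o(1).
\]
A tester would separate them with advantage at least $1/3-o(1)$, which is impossible for small $c'$.
\end{proof}

\appendix
\section{Auxiliary Tools}\label{app:tools}

\begin{fact}[Berry--Esseen, its $L^1$ form \cite{Gol10}, and Hoeffding]\label{fact:be}
Let $\vv$ be $\tau$-regular, and let $F$ be the distribution function of $\vv\cdot\x$. Then $\sup_t|F(t)-\Phi(t)|\le\tau$ and $\int|F(t)-\Phi(t)|\,dt\le\tau$. Consequently, the probability of a half-line is within $\tau$ of its Gaussian value, that of an interval is within $2\tau$, and $\bigl|\E|a+\vv\cdot\x|-\Psi(a)\bigr|\le\tau$ for all $a\in\R$. Also $\Pr[\vv\cdot\x\ge t]\le e^{-t^2/2}$ for $t\ge0$.
\end{fact}

\begin{fact}\label{fact:gauss}
\begin{enumerate}[label=(\alph*)]
\item $\Psi$ is even, $\Psi(a)=a\psi(a)+2\varphi(a)$, $\Psi'=\psi$, and $\psi'=2\varphi\le1$.
\item $\ell$ is convex, decreasing and nonnegative. For $t\ge0$, $\ell(t)\le e^{-t^2/2}$ and $\ell(-t)=\ell(t)+2t$.
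\item For all $a,a'\in\R$, $\ \Psi(a)-\psi(a')a\ge2\varphi(a')+\frac12(\psi(a)-\psi(a'))^2$.
\end{enumerate}
\end{fact}

\begin{proof}
Part (a) is a direct computation. Part (b) follows from $\ell(t)=2\E[\max(0,g-t)]=2\varphi(t)-2t\Phi(-t)$. For (c), part (a) gives
\[
\Psi(a)-\psi(a')a-2\varphi(a')=\int_{a'}^a(\psi(z)-\psi(a'))\,dz\ge\int_{a'}^a(\psi(z)-\psi(a'))\psi'(z)\,dz=\tfrac12(\psi(a)-\psi(a'))^2 .\qedhere
\]
\end{proof}

\begin{fact}[VC inequality; see \cite{DL01}]\label{fact:vc}
For any distribution on $\R^r$, a sample of size $O(r/\delta^2)$ estimates the measure of every open or closed halfspace to within $\delta$, simultaneously, with probability at least $0.99$.
\end{fact}

\begin{fact}[Hypercontractivity; see \cite{OD14}]\label{fact:hyper}
If $p$ has degree at most $d$ on the cube and $q\ge2$, then $\|p\|_q\le(q-1)^{d/2}\|p\|_2$.
\end{fact}

\begin{fact}[Weighted Weierstrass theorem]\label{fact:weier}
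Let $\omega$ be continuous and compactly supported on $[0,\infty)$, and let $c,\theta>0$. Then some polynomial $P$ satisfies $|\omega(y)-P(y)|\le\theta e^{cy}$ for all $y\ge0$.
\end{fact}

\begin{proof}
It suffices to show that the functions $y^re^{-cy}$ span a dense subspace of $C_0[0,\infty)$. Suppose a finite signed measure annihilates all of them. Its Laplace transform is analytic on the right half-plane and has all derivatives zero at $c$. So the transform vanishes, and hence so does the measure. Density follows from the Hahn--Banach theorem.
\end{proof}

\begin{fact}[Generalized Cauchy--Schwarz inequality]\label{fact:cs}
Let $\theta_1,\dots,\theta_r$ be nonnegative arrays, each indexed by a subset of a common family of indices. If every index occurs in at least two arrays, then the sum of $\prod_a\theta_a$ over all values of the indices is at most $\prod_a\|\theta_a\|_2$.
\end{fact}

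\begin{proof}
Sum over one index. Apply Cauchy--Schwarz to two of the arrays that contain it, and bound each other array containing it by its $\ell_2$ norm along that index. The resulting arrays have the same $\ell_2$ norms and one index fewer in total. Now use induction.
\end{proof}

\end{document}
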